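\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Nil}{\mathbf{0}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{{\uparrow}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ptr}{\mathsf{Ptr}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\Mark}{\mathsf{Mark}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Copy}{\mathsf{Copy}}
\newcommand{\Same}{\mathrm{Same}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Top}{\mathsf{top}}
\newcommand{\Mid}{\mathsf{mid}}
\newcommand{\hd}{\mathrm{hd}}

\title{Undecidability of Fifth-Order Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

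\begin{abstract}
We prove that higher-order matching modulo $\beta\eta$ is undecidable
at order five, the least possible order. This refutes Huet's conjecture
and the decidability theorem of Stirling (2009). We also give a
counterexample to a step in the proof of that theorem.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A matching problem is an equation $v=u$ between simply typed lambda
terms in which $u$ is closed. It is solvable if some instance of $v$ is
$\beta\eta$-equal to $u$. When both sides may contain unknowns,
solvability is undecidable at order $2$ \cite{Gold}. Huet conjectured
that matching is decidable at every order, and proved this at order $2$
\cite{Huet}. Order $3$ was settled by Dowek \cite{Dow} and order $4$ by
Padovani \cite{Pad2}, with another proof by Comon and Jurski \cite{CJ}.
Further decidable cases include a fragment of order $5$ \cite{Sch} and
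the atoms case, where right sides are constants of base type
\cite{Pad1}. In 2009 Stirling published a proof of the full conjecture
\cite{St}. Its main theorem is a computable bound on the size of a
smallest solution. The case of several base types remained on the TLCA
list of open problems \cite{TLCA}. The known negative results concern
matching modulo $\beta$ alone, which Loader proved undecidable
\cite{Lo}; see also Joly \cite{Joly} and the mechanised proof of
Dudenhefner \cite{Dud}, whose unknown has order $6$. Those reductions
rely on the absence of $\eta$.

In this paper we show that Huet's conjecture is false: matching modulo
$\beta\eta$ is undecidable at order $5$, with one unknown, one base
type and no constants. Together with \cite{Pad2}, this means that
matching of order at most $n$ is decidable exactly when $n\le 4$. The
problem stays undecidable at order $5$ if the right side is fixed to be
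the numeral $1$, or if the type of the unknown is fixed. We also obtain
a negative answer to the question in \cite{TLCA}, and undecidability of
$\beta$-matching at order $5$. These results contradict \cite{St}: no
computable bound on smallest solutions exists. We therefore also
exhibit a small solution term that the unfolding transformation of
\cite{St} turns into a non-solution.

The proof is a reduction from Post's correspondence problem. As in
\cite{Lo,Dud}, one group of equations fixes the shape of a solution and
a second group checks the computation that it represents. The use of
bound variables to name positions in an unbounded structure goes back
to the undecidability proofs for lambda definability \cite{Lo1} and
intersection type inhabitation \cite{Urz}. The difficulty with $\eta$
is that a solution can run its arguments on trial inputs, discover
which equation it is in, and treat each equation separately. Our
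arguments that check the computation are operators on words which
differ only in how they repeat letters that have already occurred. The
corresponding right sides have no repeated letters. A trial run can
then only add repetitions, and so is of no use to a solution. Yet
repetitions are enough to compare the positions of bound variables.

Section~\ref{matching} fixes the problem and Section~\ref{prelim}
collects facts about words. In Section~\ref{layouts} we define a
combinatorial problem about layouts and show it to be undecidable.
Section~\ref{operators} translates it into equations. Their solutions
are analysed in Section~\ref{shape}, and the reduction is completed in
Section~\ref{counting}. Section~\ref{restrict} treats a fixed right side
and a fixed type. Section~\ref{unfold}, which can be read on its own,
contains the counterexample to unfolding.

\section{Matching and interpolation}
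\label{matching}

We follow the conventions of \cite{St}. There is one base type $\Nil$,
of order $1$. The type $A_1\to\dots\to A_n\to\Nil$ is written
$(A_1,\dots,A_n,\Nil)$, and its order is one more than the largest order
of an $A_i$. Terms may contain typed constants; those that do not are
\emph{pure}. Equality of terms is $\beta\eta$-equality, and normal forms
are $\eta$-long. For background see \cite{BDS}.

\begin{defi}
A \emph{matching problem} is an equation $v=u$ between terms of the same
type, with $u$ closed. Its \emph{unknowns} are the free variables of
$v$, and its \emph{order} is the largest order of an unknown. A
\emph{solution} is a substitution for the unknowns that makes the two
sides equal.
\end{defi}

Our problems have a single unknown $X$. A \emph{system} is a finite
family of equations $v_i=u_i$ of type $\Nil$ between pure terms, where
$X$ does not occur in the $u_i$. The free variables $\overline z$ other
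than $X$ are its \emph{parameters}. The system abbreviates the matching
problem
\[ \lambda y\overline z.\,y\,v_1\dots v_m=
   \lambda y\overline z.\,y\,u_1\dots u_m, \]
so a solution cannot mention the parameters. The following standard
observation (compare \cite{SD}) makes the choice of constants
irrelevant.

\begin{fact}\label{pure}
Assume $v$ and $u$ are pure and the type of $X$ has a closed pure
inhabitant $t_0$. If $v=u$ is solvable then it has a closed pure
solution.
\end{fact}
\begin{proof}
Let $\lambda\overline y.M$ be a solution, with $M:\Nil$. Replace each of
its constants and free variables $c$ by $c'\,\overline y$, where $c'$ is
fresh, and call the result $t'$. Substituting $\lambda\overline y.c$ for
each $c'$ takes the normal form of $v\{t'/X\}$ to $u$. An outermost $c'$
in that normal form would give an occurrence of $c$ in $u$. So there is
none, and $t'$ is a solution whatever is substituted for the $c'$.
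Substitute $\lambda\overline y\,\overline w.\,t_0\,\overline y$, with
$\overline w$ of the appropriate types.
\end{proof}

An \emph{interpolation problem} is a finite family of equations
$X\,v_1\dots v_n=u$ of type $\Nil$ in which the $v_j$ and $u$ are
closed. Its solutions may use the constants of the equations.

\begin{fact}\label{interp}
Assume the type of $X$ has a closed pure inhabitant, and each equation
of a system has the form $X\,v_1\dots v_n=u$ with $X$ not in the $v_j$.
Take two copies of the system, replacing the parameters by two disjoint
sets of constants. The resulting interpolation problem is solvable if,
and only if, the system is.
\end{fact}
\begin{proof}
A closed pure solution of the system solves both copies. Conversely,
let $t$ solve both, and let $t^*$ be $t$ with its constants renamed to
fresh ones. If a fresh constant occurred in the normal form of
$t^*v_1\dots v_n$ then the constant that it renames would occur in both
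copies of $u$. Hence none occurs, and $t^*$ solves the system.
\end{proof}

\section{Preliminaries}
\label{prelim}

Let $S=(\Nil,\Nil)$. A \emph{letter} is a variable of type $S$, and a
\emph{terminal} is a variable of type $\Nil$. A pure term is \emph{flat}
if each of its free variables is a letter or a terminal. We identify a
\emph{string} of letters $s=x_1\dots x_k$ with the term
$\lambda w.x_1(\dots(x_kw))$. So the empty string $\eps$ is the identity
and concatenation is composition.

The normal form of a flat term of type $\Nil$ is a \emph{word} $s\,d$,
a string applied to a terminal. A flat term of type $S$ is either a
string or $\ex W$ for a word $W$, where $\ex N$ stands for $\lambda w.N$
with $w$ not free in $N$. We write $s|x$ for the part of $s$ before the
first $x$, which is all of $s$ if there is no $x$, and $s\setminus Y$
for $s$ with the letters in $Y$ deleted. If $x$ occurs in $s$ then
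substituting $\ex N$ for $x$ in $s\,d$ gives $(s|x)\,N$.

\begin{defi}
A \emph{repetition} in a word or string is an occurrence of a letter
other than its first. Deleting all repetitions gives the
\emph{skeleton}. We write $W\sqsubseteq W'$ if $W$ results from $W'$ by
deleting some repetitions, and $W\approx W'$ if $W$ and $W'$ have the
same skeleton.
\end{defi}

\noindent
In both cases $W$ and $W'$ have the same terminal. Both relations are
preorders and are preserved by prefixing a letter. If $W\sqsubseteq W'$
and $W'$ has no repetitions then $W=W'$.

\begin{fact}\label{subst}
The relations $\sqsubseteq$ and $\approx$ are preserved by substituting
flat terms for letters and terminals.
\end{fact}
\begin{proof}
It suffices to treat one deletion, $s\,x\,s'\,W\sqsubseteq
s\,x\,s'\,x\,W$, and one variable. Substituting for the terminal changes
only $W$. If a string replaces a letter then the second image of $x$
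consists of repetitions. If $\ex N$ replaces a letter of $s\,x\,s'$ then
the two sides become equal. If it replaces any other letter then only
$W$ changes.
\end{proof}

Let $\le$ be either $\sqsubseteq$ or $\approx$. For flat $M$ and $N$ of
the same type, write $M\le N$ if $M\overline L\le N\overline L$ for all
flat arguments $\overline L$ that give type $\Nil$.

\begin{prop}\label{context}
Assume $C:\Nil$ is pure and its free variables are letters, terminals
and $x_1,\dots,x_k$. If $M_i\le N_i$ for each $i$ then
$C\{\overline M/\overline x\}\le C\{\overline N/\overline x\}$.
\end{prop}
\begin{proof}
This is the usual argument with a logical relation \cite{Stat85}. On
flat terms modulo $\beta\eta$, let $R$ be $\le$ at type $\Nil$. At a
function type let $M\mathrel R N$ if $ML\mathrel R NL'$ whenever
$L\mathrel R L'$. By induction on a pure term, substituting related
terms for its free variables gives related terms. Letters and terminals
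are related to themselves, so every flat term is. If $M\le N$ and
$\overline L\mathrel R\overline L'$ then
$M\overline L\le N\overline L\le N\overline L'$. Hence
$M_i\mathrel R N_i$, and the result follows.
\end{proof}

\section{Layouts}
\label{layouts}

Fix a finite set $K$ of \emph{kinds}, an extra kind $\omega\notin K$,
and a finite set $\Ptr$ of \emph{pointer names}. There are three further
names $a,b,f$, the \emph{channels}. Let $V=\Ptr\cup\{a,b,f\}$. For
$i\ge1$ let $V_i$ consist of a letter $v_i$ for each $v\in V$, and let
$V_0=\{a_0,b_0,f_0\}$. These letters have \emph{level} $i$ and $0$
respectively. A letter $p_i$ with $p\in\Ptr$ is a \emph{pointer}.

\begin{defi}
A \emph{layout} $L$ consists of kinds $k_1,\dots,k_n\in K$, where
$n\ge0$, and strings $C_1,\dots,C_{n+1}$, its \emph{blocks}. Block $C_j$
is $a_{j-1}$ followed by a string of pointers of level less than $j$.
It has kind $k_j$, where $k_{n+1}=\omega$. The layout is \emph{proper}
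if each pointer of level at most $n$ occurs exactly once in
$C_1\dots C_{n+1}$.
\end{defi}

In a proper layout we order letters by their position in
$C_1\dots C_{n+1}$, and regard each $b_i$ as lying beyond the end.
Notice that $a_i$ begins block $i+1$.

\begin{defi}
A \emph{trigger map} is a function
$\kappa:K\cup\{\omega\}\to\Ptr\cup\{a,-\}$ with
$\kappa(\omega)\in\{a,-\}$. In a proper layout, \emph{span $j$} for
$\kappa$ is
\begin{enumerate}[(1)]
\item empty, if $\kappa(k_j)=-$;
\item the block $C_j$, if $\kappa(k_j)=a$;
\item the set of letters $x$ with $a_{j-1}\le x<p_j$, if
$\kappa(k_j)=p\in\Ptr$.
\end{enumerate}
\end{defi}

\begin{defi}
A \emph{condition} is a triple $(x,y,\kappa)$, where $\kappa$ is a
trigger map, $x\in\Ptr\cup\{a\}$, $y\in\Ptr\cup\{b\}$ and $x\ne y$. It
\emph{holds at level $i$} of a proper layout if $x_i<y_i$ and, for every
$j>i$, span $j$ contains $y_i$ whenever it contains $x_i$. A
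\emph{constraint} $(k,x,y,\kappa)$, where $k\in K$, requires the
condition to hold at every level $i$ with $k_i=k$.

A \emph{layout problem} consists of $K$, $\Ptr$, a kind $\Top\in K$ and
a finite set $\Gamma$ of constraints. A solution is a proper layout
with $k_1=\Top$ that satisfies them all.
\end{defi}

Two conditions have names. $\Same(x,y)$ is $(x,y,\kappa)$ with $\kappa$
constantly $a$. It says that $x_i<y_i$ and that they are in the same
block. For $T\subseteq K\cup\{\omega\}$, the condition $\In(x,T)$ is
$(x,b,\kappa)$ where $\kappa$ is $-$ on $T$ and $a$ elsewhere. As no span
contains $b_i$, it says that the block of $x_i$ has its kind in $T$. In
particular, $\In(a,T)$ says that $k_{i+1}\in T$.

\begin{prop}\label{pcp}
It is undecidable whether a layout problem has a solution.
\end{prop}
\begin{proof}
Given finitely many pairs $(\alpha_k,\alpha'_k)$, $k\in I$, of strings
over an alphabet $\Sigma$, it is undecidable whether some nonempty
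sequence of indices gives the same concatenation on both sides
\cite{Post}. Replace each symbol $c$ in these strings by $c\#$, where
$\#$ is new; this does not affect the answer. Let $K$ be the disjoint
union of $\{\Top,\Mid\}$, $I$ and $\Sigma\cup\{\#\}$. The pointer names
are $q$, the names $g,p^0,\dots,p^N$ and their primed copies, where $N$
is the greatest length of a string in the pairs.

The blocks with kinds in $\Sigma\cup\{\#\}$ will form a tape, which is
read by two heads. Put $\alpha_{\Mid}=\eps$. If $k_i=k\in I\cup\{\Mid\}$
then the \emph{head} of level $i$ is $p_i^{|\alpha_k|}$. Let
$\kappa_{\hd}$ send each such $k$ to $p^{|\alpha_k|}$. For
$c\in\Sigma\cup\{\#\}$ let $\kappa_c$ send $c$ to $q$. These maps send
all other kinds to $-$. The constraints are as follows.
\begin{enumerate}[(L1)]
\item For $\Top$: $\In(a,I)$. For $k\in I$: $\In(a,I\cup\{\Mid\})$. For
$\Mid$: $\In(a,\{\#\})$.
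\item For $c\in\Sigma\cup\{\#\}$: $\Same(a,q)$. For $\Mid$:
$\Same(a,p^0)$.
\item For $k\in I\cup\{\Top\}$: $(a,g,\kappa_{\hd})$,
$(p^0,b,\kappa_{\hd})$ and $\Same(g,p^0)$.
\item For $k\in I$, writing $\#\alpha_k=c_0c_1c_2\dots$, and for
$1\le l\le|\alpha_k|$: $\In(p^l,\{c_l\})$ and
$(p^{l-1},p^l,\kappa_{c_{l-1}})$.
\item The constraints (L2)--(L4) again, with $g'$, $p'^l$ and
$\alpha'_k$ in place of $g$, $p^l$ and $\alpha_k$, also in the
definition of $\kappa_{\hd}$.
\item For $\Top$: $\Same(p^0,p'^0)$.
\end{enumerate}

Assume there is a solution. By (L1) there is $m\ge2$ with
$k_2,\dots,k_m\in I$, $k_{m+1}=\Mid$ and $k_{m+2}=\#$. For
$2\le i\le m+1$ let $\nu_i$ be the number of the block containing the
head of level $i$. By (L2), $\nu_{m+1}=m+2$.

Let $1\le i\le m$. Span $i+1$ for $\kappa_{\hd}$ runs from $a_i$ to just
before the head of level $i+1$. By (L3) it contains $g_i$ but not
$p^0_i$. So that head lies between $g_i$ and $p^0_i$. These two share a
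block, and therefore $p^0_i$ is in block $\nu_{i+1}$.

Next let $2\le i\le m$ and suppose that $p^{l-1}_i$ is in a block $j$ of
kind $c_{l-1}$, in the notation of (L4). Then $j>i$. By (L2), span $j$
for $\kappa_{c_{l-1}}$ consists of block $j$ and part of block $j+1$. By
(L4) it contains $p^l_i$, whose block has kind $c_l\ne c_{l-1}$. So
$p^l_i$ is in block $j+1$. By downward induction on $i$, the kinds of
blocks $\nu_{i+1}+1,\dots,\nu_i$ spell $\alpha_{k_i}$ and block $\nu_i$
has kind $\#$. Hence the blocks after $m+2$, up to and including the
block of $p^0_1$, spell $\alpha_{k_m}\dots\alpha_{k_2}$. The same holds
with primes, and (L6) gives
\begin{equation}\label{post}
\alpha_{k_m}\dots\alpha_{k_2}=\alpha'_{k_m}\dots\alpha'_{k_2}.
\end{equation}

Conversely, assume (\ref{post}) with $m\ge2$. Take the kinds
$\Top,k_2,\dots,k_m,\Mid,\#$, followed by the symbols of the common
string. Put $\nu_{m+1}=m+2$ and $\nu_i=\nu_{i+1}+|\alpha_{k_i}|$ for
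$2\le i\le m$. For $1\le i\le m$ place $g_i$ and $p^0_i$ in block
$\nu_{i+1}$. For $2\le i\le m$ and $1\le l\le|\alpha_{k_i}|$ place
$p^l_i$ in block $\nu_{i+1}+l$. Do the same with primes. Every remaining
pointer of level $i$ goes in block $i+1$. Within a block, the pointers
named $g$ or $g'$ come first and the one named $q$ comes last. The
others are in order of decreasing level, with unprimed before primed at
each level.

Then (L1), (L2), (L6) and all the $\Same$ and $\In$ conditions hold by
construction. For (L3), the only span $j>i$ that contains $a_i$ is span
$i+1$, which contains $g_i$; and $p^0_i$ lies after the heads of all
levels greater than $i$. For (L4), let $p^{l-1}_i$ be in block $j$.
Block $j-1$ has a different kind, so span $j$ is the only span for
$\kappa_{c_{l-1}}$ that meets block $j$. It contains $p^l_i$ because
$q_j$ is last in block $j+1$. The argument for (L5) is the same.
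\end{proof}

\section{Operators and their equations}
\label{operators}

Fix a layout problem. Define the types
\[ B=(S,\dots,S,\Nil),\quad H=(S,S,S,\Nil),\quad O=B\to H,\quad
   A=(O,\dots,O,H,S,S,S,\Nil). \]
Here $B$ has one argument for each name in $V$, and $A$ has one argument
$O$ for each kind in $K$. The orders are $3$, $3$, $4$ and $5$. The
unknown $X$ has type $A$. The intended solutions are the following
terms.

\begin{defi}
The term of a layout $L$ is
$t_L=\lambda\overline r\,z\,a_0b_0f_0.\,M_0$, where
$\overline r=(r_k)_{k\in K}$ and
\[ M_{j-1}=r_{k_j}\,(\lambda V_j.M_j)\;C_j\;b_{j-1}\;f_{j-1}
   \quad(1\le j\le n),\qquad M_n=z\;C_{n+1}\;b_n\;f_n. \]
\end{defi}

An \emph{operator} is a flat term of type $O$. For $m:B$, let
$m\la v\mapsto G,\dots\ra$ be $m$ applied to all its arguments: $G$ in
position $v$, and so on, and $\eps$ in every position not listed. An
entry $x\mapsto x$ for a channel $x$ is shortened to $x$. The basic
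operator is
\[ \Id=\lambda m\,a\,b\,f.\;m\la a,b,f\ra. \]
Let $e$ be a new letter. For $Y\subseteq V$, the operator $\Mark_Y$ is
obtained from $\Id$ by prefixing $e$ to the argument of $m$ in each
position in $Y$. So a pointer position in $Y$ receives $e$ and a channel
$x\in Y$ receives the string $e\,x$. For a channel $y$, with $y'$ and
$y''$ the other two channels, let
\[ \Rep_y=\lambda m\,a\,b\,f.\;
   m\la\,y\mapsto\lambda w.\,m\la y\mapsto\ex(y\,w)\ra,\;y',\;y''\,\ra. \]
For distinct $x\in\Ptr\cup\{a\}$ and $y\in\Ptr\cup\{b\}$, the following
term, in which $m$ and $f$ are free, will count occurrences of $x$
before $y$:
\[ F_{x,y}=\lambda w.\;m\big\la\,
   x\mapsto\ex\, m\la x\mapsto f,\;y\mapsto\ex w,\;f\mapsto\ex w\ra,\;\;
   y\mapsto\ex(f(fw)),\;\;f\mapsto\ex(f(fw))\,\big\ra. \]
Finally, let $v\in\Ptr\cup\{a,-\}$ and let $F$ be $f$ or some $F_{x,y}$.
Put
\begin{align*}
N_-&=m\la b,\;f\mapsto F\ra,\\
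N_v&=m\la v\mapsto\ex(a\,N_-),\;b,\;f\mapsto F\ra\qquad(v\ne-),\\
\Copy_{v,F}&=\lambda m\,a\,b\,f.\;
   m\la a\mapsto\ex(a\,N_v),\;b,\;f\mapsto F\ra.
\end{align*}

A flat $m:B$ has the form $\lambda V.\,s\,d$, where $s$ may contain
letters outside $V$. For such an $m$ we call the word $\Phi\,m\,a\,b\,f$
the \emph{output} of the operator $\Phi$, the letters $a,b,f$ being
chosen not free in $m$. Direct substitution gives the following.

\begin{fact}\label{outputs}
Let $m=\lambda V.\,s\,d$. Write $\overline s=s\setminus\Ptr$ and
$\widehat s=\overline s\setminus\{a\}$.
\begin{enumerate}[\em(1)]
\item The output of $\Id$ is $\overline s\,d$.
\item The output of $\Rep_y$ is $\overline s\,d$ with each $y$ replaced
by $((s|y)\setminus V)\,y$.
\item The output of $\Copy_{v,f}$ is $\overline s\,d$ if $a$ is not in
$s$. Otherwise it is
\[ \widehat{s|a}\;\,a\;\,\widehat{s|v}\;\,a\;\,\widehat s\;d
   \quad\text{if $v$ occurs in $s$},\qquad
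   \widehat{s|a}\;\,a\;\,\widehat s\;d
   \quad\text{if $v=-$ or $v$ does not occur in $s$}. \]
The output of $\Copy_{v,F}$ is the same with $F$ substituted for $f$.
\item Assume $f$ occurs in $s$, and let $c$ be the number of occurrences
of $x$ in $(s|f)|y$. Then $F_{x,y}$ is a string. It contains $f$ exactly
$c$ times if $c>0$ and twice if $c=0$. Its other letters occur in
$(s|f)\setminus V$.
\end{enumerate}
\end{fact}

\begin{defi}
An operator $\Phi$ is \emph{tame} if $\Phi\approx\Id$.
\end{defi}

\begin{prop}\label{tame}
The operators $\Rep_y$ and $\Copy_{v,F}$ are tame.
\end{prop}
\begin{proof}
By Fact~\ref{subst} it is enough that each output has the skeleton of
$\overline s\,d$. The letters inserted by $\Rep_y$ are repetitions. For
$\Copy_{v,f}$, assume $s=s_1\,a\,s_2$ with $s_1=s|a$. A second $a$ in the
output is a repetition, and $\widehat{s|v}$ is a prefix of $\widehat s$.
So the output has the skeleton of
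$\widehat{s_1}\,a\,\widehat{s_1}\,\widehat{s_2}\,d$, which is that of
$\overline s\,d$. By Fact~\ref{subst}, the output of $\Copy_{v,F}$ has
the skeleton of $(\overline s\,d)\{F/f\}$. By Fact~\ref{outputs}(4) this
substitution only adds repetitions.
\end{proof}

The parameters of our system are the letters $a,b,f,e,h$ and a terminal
$d$. For a family $\Phi=(\Phi_k)_{k\in K}$ of operators and a string
$\zeta$ over $a,b,f,h$, the \emph{seed}, let
\[ X[\Phi,\zeta]=X\;(\Phi_k)_{k\in K}\;(\lambda a\,b\,f.\,\zeta\,d). \]
This has type $H$. A single operator stands for the constant family.

\begin{defi}
The \emph{shape equations} are the following, where $x$ and $y$ range
over the channels, $Y_a=\{b,f\}$, $Y_b=V\setminus\{b\}$ and
$Y_f=V\setminus\{f\}$.
\begin{align*}
X[\Mark_V,\,h]\;a\;b\;f&=h\,d \tag{S1}\\
X[\Mark_{Y_x},\,hx]\;a\;b\;f&=hx\,d \tag{S2}\\
X[\Rep_y,\,xy]\;a\;b\;f&=xy\,d\qquad(x\ne y) \tag{S3}\\
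X[\Mark_{\Ptr},\,ha]\;(\ex d)\;b\;f&=h\,d \tag{S4}
\end{align*}
\end{defi}

For a trigger map $\kappa$, let $\zeta_\kappa$ be $aabf$ if
$\kappa(\omega)=a$ and $abf$ otherwise. Let $\Psi^\kappa$ be the family
with $\Psi^\kappa_k=\Copy_{\kappa(k),f}$. For a constraint
$\gamma=(k,x,y,\kappa)$, let $\Psi^\gamma$ be $\Psi^\kappa$ with its
$k$th member changed to $\Copy_{\kappa(k),F_{x,y}}$. Let $\kappa_0$ be
constantly $-$, and let $\Gamma_0$ consist of the constraints
$(k,p,b,\kappa_0)$ for all $k\in K$ and $p\in\Ptr$. Let $\kappa_*$ be
$-$ at $\Top$ and $a$ elsewhere.

\begin{defi}
The \emph{counting equations} are
\begin{align*}
X[\Psi^\gamma,\zeta_\kappa]\;\eps\;b\;f&=bf\,d
  \qquad(\gamma=(k,x,y,\kappa)\in\Gamma\cup\Gamma_0), \tag{C$_\gamma$}\\
X[\Psi^{\kappa_*},\zeta_{\kappa_*}]\;a\;b\;f&=abf\,d. \tag{C$_*$}
\end{align*}
The system $P$ consists of the shape equations and the counting
equations.
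\end{defi}

Call an equation of $P$ \emph{tame} if it is an instance of (S3) or a
counting equation. In a tame equation all operators are tame and the
right side has no repetitions.

\section{The shape of solutions}
\label{shape}

\begin{fact}\label{easy}
For every layout $L$, the term $t_L$ satisfies the shape equations.
\end{fact}
\begin{proof}
In (S1) the seed uses no channel. In (S2) it uses only $x$, and hence
only the letters $x_j$ and, when $x=a$, the pointers. None of these is
marked. In (S4), each block $C_j$ begins with $a_{j-1}$, so $\ex d$ is
reached before any pointer. In (S3), downward induction using
Fact~\ref{outputs}(2) shows that $M_j$ evaluates to $x_jy_j\,d$ with
pointers of level at most $j$ inserted. There are no pointers of level
$0$.
\end{proof}

For the rest of this section, $t=\lambda\overline r\,z\,a_0b_0f_0.\,M_0$
is any closed pure term in normal form that satisfies the shape
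equations. We extract a layout from it.

\begin{prop}\label{spine}
There are $n\ge0$, kinds $k_1,\dots,k_n$ and terms $G(x_j):S$, for
channels $x$ and $1\le j\le n+1$, such that
\begin{align*}
M_{j-1}&=r_{k_j}\,(\lambda V_j.M_j)\;G(a_j)\;G(b_j)\;G(f_j)
   \qquad(1\le j\le n),\\
M_n&=z\;G(a_{n+1})\;G(b_{n+1})\;G(f_{n+1}).
\end{align*}
\end{prop}
\begin{proof}
Assume $M_0,\dots,M_{j-1}$ have the first form. No terminal is in scope
at $M_j$, so its head is some $r_k$, or $z$, or a letter. The left side
of (S1) reduces to an instance of $M_j$ in which each letter of positive
level is replaced by a term $\lambda w.e(\dots)$. If the head were a
letter then the normal form would begin with $e$, $a$, $b$ or $f$, and
not with $h$. So the head is $z$ or some $r_k$, and as $t$ is finite we
eventually reach $z$.
\end{proof}

We call the $G(x_j)$ \emph{wrappers}. The free variables of $G(x_j)$ are
among $\overline r$, $z$ and the letters of level less than $j$. For a
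wrapper $G$, let $G[\Phi,\zeta]$ be the flat term obtained by putting
$\Phi$ for $\overline r$ and $\lambda abf.\,\zeta\,d$ for $z$.

Suppose we put $\Id$ for every $r_k$ in $G(x_j)$ but leave $z$ free. The
normal form is either a string or $\lambda w.\,s\,(z\dots)$ for a string
$s$. In the first case the wrapper is \emph{plain} and the string is
denoted $s(x_j)$.

\begin{fact}\label{wrap}
Let $G=G(x_j)$.
\begin{enumerate}[\em(1)]
\item If $G$ is plain and $\Phi$ consists of tame operators then
$G[\Phi,\zeta]$ is a string with the same skeleton as $s(x_j)$.
\item If $G$ is plain then $G[\Mark_Y,\zeta]$ is $s(x_j)$ with zero or
more occurrences of $e$ inserted.
\item If $G$ is not plain and $\zeta$ begins with $h$ then $h$ occurs in
the normal form of $G[\Mark_Y,\zeta]$.
\end{enumerate}
\end{fact}
\begin{proof}
Part (1) is Proposition~\ref{context} for $\approx$. Parts (2) and (3)
hold because substituting $\eps$ for $e$ turns $G[\Mark_Y,\zeta]$ into
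$G[\Id,\zeta]$.
\end{proof}

\begin{defi}
If $G(x_j)$ is plain, draw an edge from $x_j$ to each channel letter
that occurs in $s(x_j)$. A channel letter is \emph{active} if it is
reachable, by zero or more edges, from one of $a_{n+1}$, $b_{n+1}$,
$f_{n+1}$.
\end{defi}

\begin{prop}\label{active}
Let $x$ be a channel. Every letter reachable from $x_{n+1}$ has the form
$x_j$, and $x_0$ is reachable. If $x_j$ is reachable and $j\ge1$ then
$G(x_j)$ is plain, and for $x\ne a$ the string $s(x_j)$ contains no
pointer.
\end{prop}
\begin{proof}
Reducing the left side of (S2) along $M_0,\dots,M_n$ binds each letter
$v$ to a value $[v]:S$, as follows. For a channel $y$, $[y_0]=y$. The
value of a pointer $p_j$ is $e$ if $p\in Y_x$ and $\eps$ otherwise. For
$j\ge1$, $[y_j]$ is $G(y_j)[\Mark_{Y_x},hx]$ with the letters of lower
level replaced by their values, prefixed by $e$ if $y\in Y_x$ and
$j\le n$. The equation says that $[x_{n+1}]\,d=x\,d$.

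Call a term \emph{soiled} if its normal form contains $e$ or $h$.
Consider a composite of terms each of which is a string or soiled. If
some factor is soiled then so is the composite, because only strings
precede the first soiled factor. Using Fact~\ref{wrap}(2) and (3),
induction on the level now shows that every value is a string or soiled.
It also shows the following for $j\ge1$. If $[y_j]$ is not soiled then
$G(y_j)$ is plain, no letter of $s(y_j)$ has a soiled value, and $[y_j]$
is the concatenation of these values.

Now $[x_{n+1}]$ is not soiled, so it is the string $x$. Hence the value
of every reachable letter, and of every pointer in its string, is a
factor of $x$. This excludes the other channels and, when $x\ne a$, the
pointers. The letter $x$ itself can only come from $x_0$.
\end{proof}

Let $s^\circ(x_j)$ be the skeleton of $s(x_j)$. Let $t^\circ$ be the
result of replacing $G(x_j)$ in $t$ by $s^\circ(x_j)$ for every active
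$x_j$ with $j\ge1$.

\begin{prop}\label{deflate}
Every tame equation satisfied by $t$ is satisfied by $t^\circ$.
\end{prop}
\begin{proof}
Let the equation have operators $\Phi$ and seed $\zeta$. For active
$x_j$, Fact~\ref{wrap}(1) gives
$s^\circ(x_j)\sqsubseteq G(x_j)[\Phi,\zeta]$. By Fact~\ref{subst} this
remains true when both sides are abstracted over the letters of level
less than $j$. By Proposition~\ref{context}, the left side of the
equation for $t^\circ$ is related by $\sqsubseteq$ to that for $t$. The
latter has no repetitions, so they are equal.
\end{proof}

Given a tame equation, let $W_j$ be the word to which the subterm $M_j$
of $t^\circ$ evaluates when the operators and the seed are substituted.
The word $W_{j-1}$ is obtained from the output of $\Phi_{k_j}$ on
$\lambda V_j.W_j$ by substituting wrappers for channels. By tameness,
this output has the same letters as that of $\Id$. So, by downward
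induction, only active channel letters occur in $W_j$, and the wrappers
of inactive letters are never used.

The next result says that no channel can bypass a level that another
channel uses.

\begin{prop}\label{nobypass}
At each level, either all three channel letters are active or none is;
call the level active in the first case. Let $j\ge1$ be active and let
$j^-$ be the greatest active level below it. Then
$s^\circ(b_j)=b_{j^-}$ and $s^\circ(f_j)=f_{j^-}$, and $s^\circ(a_j)$ is
$a_{j^-}$ followed by pointers.
\end{prop}
\begin{proof}
Levels $0$ and $n+1$ are active. Fix channels $x\ne y$ and consider
(S3), which $t^\circ$ satisfies. By Fact~\ref{outputs}(2),
$W_{j-1}=\theta_j(W_j)$. Here $\theta_j$ is the substitution that erases
the pointers of level $j$, fixes the letters of lower level, and acts on
$x_j$ and $y_j$, when they are active, by
\[ \theta_j(x_j)=s^\circ(x_j),\qquad
   \theta_j(y_j)=\big((W_j|y_j)\setminus V_j\big)\;s^\circ(y_j). \]
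Define $Q_n=s^\circ(x_{n+1})$ and $Q_{j-1}=\theta_j(Q_j)$. Then $Q_j$ is
a prefix of $W_j$ whose channel letters are active and of the form
$x_i$. Following edges shows that, for $j\le n$, an active $x_j$ occurs
in $Q_j$ and an active $y_j$ occurs in $W_j$.

Call $x_i$ \emph{productive} if $x_0$ is reachable from it. Since $x_0$
occurs in $Q_0$, every $Q_j$ contains a productive letter. Each
occurrence of a productive $x_i$ in $W_j$ gives an occurrence of $x_0$
in $W_0=x_0y_0\,d$. So $W_j$ has at most one such occurrence.

Suppose $y_j$ is active, $1\le j\le n$. Then $Q_j$ is a prefix of
$W_j|y_j$. So any $x_i$ in $Q_j$ with $i<j$ occurs twice in $W_{j-1}$,
and is not productive. It follows that $x_j$ occurs in $Q_j$ and is
productive. In particular, $x_j$ is active. As $x$ and $y$ were
arbitrary, this proves the first claim, and also that every active
letter is productive. Therefore $x_j$ is the only channel letter in
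$Q_j$ when $j\le n$ is active.

Now let $j\ge1$ be active. The string $s^\circ(x_j)$ is a factor of
$Q_{j-1}$. Its channel letters are active, so they have level at most
$j^-$ and survive into $Q_{j^-}$. Hence $x_{j^-}$ is the only channel
letter that can occur in $s^\circ(x_j)$. It does occur, as $x_j$ is
productive, and it occurs once, as $s^\circ(x_j)$ is a skeleton. For
$x\ne a$ there are no pointers, by Proposition~\ref{active}.

It remains to show that $s(a_j)$, and so $s^\circ(a_j)$, does not begin
with a pointer. Otherwise take the greatest active $j$ for which it
does. Evaluate (S4) on $t$, with values defined as in the proof of
Proposition~\ref{active}. Now pointers have value $e$ and
$[a_0]=\ex d$. By Fact~\ref{wrap}(2), $[a_j]$ begins with $e$. For each
active $i>j$ the string $s(a_i)$ begins with $a_{i^-}$, so by induction
$[a_i]$ begins with $e$ too. The left side of (S4) then begins with
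$he$, a contradiction.
\end{proof}

\begin{prop}\label{extract}
There is a layout $L$ such that $t_L$ satisfies every tame equation that
$t$ satisfies. Its kinds are the $k_j$ for the active levels
$1\le j\le n$, in order.
\end{prop}
\begin{proof}
Let $j$ be inactive. In a tame equation $W_j$ contains none of $a_j$,
$b_j$, $f_j$. By Fact~\ref{outputs}, $W_{j-1}$ is then $W_j$ with the
pointers of level $j$ erased. So we may replace $M_{j-1}$ in $t^\circ$
by $M_j$, with $\eps$ substituted for the letters of level $j$. Do this
for all inactive levels and renumber the others. By
Proposition~\ref{nobypass} the result has the form $t_L$, and
Proposition~\ref{deflate} completes the proof.
\end{proof}

\section{Counting and undecidability}
\label{counting}

It remains to evaluate the counting equations on $t_L$. Fix a layout $L$
and a trigger map $\kappa$, and assume that $L$ is proper or
$\kappa=\kappa_0$. Define strings by $Z_{n+1}=\eps$ and
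$Z_{j-1}=D_jE_j$ for $1\le j\le n+1$, where
\[ E_j=C_j\,(Z_j\setminus V_j),\qquad
   D_j=\begin{cases}
   \eps&\text{if }\kappa(k_j)=-,\\
   C_j\,\big((Z_j|v_j)\setminus V_j\big)&\text{if }\kappa(k_j)=v\ne-.
   \end{cases} \]
For $j\le n$ the string $Z_j$ begins with $a_j$, and its letters are
$a_j$ and the pointers of level at most $j$ in $C_{j+1}\dots C_{n+1}$.
So if $\kappa(k_j)=v\ne-$ then $v_j$ occurs in $Z_j$.

\begin{prop}\label{evaluate}
Let $\gamma=(k,x,y,\kappa)$. The term $t_L$ satisfies
\emph{(C$_\gamma$)} if, and only if, $x_i$ occurs exactly once in
$Z_i|y_i$ for each $i$ with $k_i=k$. For proper $L$, it satisfies
\emph{(C$_*$)} if, and only if, $k_1=\Top$.
\end{prop}
\begin{proof}
We claim that with the operators and seed of (C$_\gamma$) the term $M_j$
evaluates to $Z_j\,b_j\,U_j\,d$, where $U_j$ consists of pointers and at
least one $f_j$. For $j=n$ this holds with $U_n=f_n$. For the step from
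$j$ to $j-1$, apply Fact~\ref{outputs}(3) to $s=Z_jb_jU_j$, which begins
with $a_j$. Then substitute $C_j$, $b_{j-1}$ and $f_{j-1}$ for the
channels. The result is $Z_{j-1}\,b_{j-1}\,U_{j-1}\,d$, where $U_{j-1}$
is $U_j$ with the pointers of level $j$ erased and each $f_j$ replaced
by a string. If $k_j\ne k$ this string is $f_{j-1}$. If $k_j=k$ then, by
Fact~\ref{outputs}(4), it consists of pointers and at least one
$f_{j-1}$, and it has just one $f_{j-1}$ precisely when $x_j$ occurs
once in $Z_j|y_j$.

At level $0$ no pointers remain, and the equation replaces $a_0$ by
$\eps$. So its left side is $bf^c\,d$, where $c$ is the product over all
$j$ of the number of $f_{j-1}$ in these strings. This gives the first
statement. In the same way, the left side of (C$_*$) is $abf\,d$ if
$\kappa_*(k_1)=-$ and $aabf\,d$ otherwise.
\end{proof}

\begin{exa}
Let $n=2$, $C_2=a_1p_1$ and $C_3=a_2p_2q_1q_2$. Let $\kappa(k_2)=p$ and
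$\kappa(\omega)=-$. Span $2$ contains $p_1$ but not $q_1$, and
$Z_1=a_1p_1\,a_1p_1q_1$ has $p_1$ twice before $q_1$. If $p_2$ and $q_1$
are exchanged in $C_3$ then the span contains both. Now
$Z_1=a_1p_1q_1\,a_1p_1q_1$ has $p_1$ once before the first $q_1$. \qed
\end{exa}

\begin{prop}\label{spans}
Assume $L$ is proper and $1\le i\le n$. The condition $(x,y,\kappa)$
holds at level $i$ if, and only if, $x_i$ occurs exactly once in
$Z_i|y_i$.
\end{prop}
\begin{proof}
The string $D_j$ is a prefix of $E_j$. So, by downward induction, $E_j$
and $Z_{j-1}$ both have as skeleton $C_j\dots C_{n+1}$ with the letters
of level at least $j$ deleted. It follows that a letter of $E_j$ occurs
in $D_j$ exactly when it belongs to span $j$.

For a string $s$ let $c(s)$ be the number of occurrences of $x_i$ in
$s|y_i$. If $y_i<x_i$ then $c(Z_i)=0$ and the condition fails. Assume
$x_i<y_i$, and let $x_i$ be in block $l$, so that $l>i$. No span $j>l$
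contains $x_i$. We have $c(E_l)=1$, and $c(E_j)=c(Z_j)$ for $i<j<l$.

Let $i<j\le l$. Span $j$ is empty or an interval that starts no later
than $x_i$, so it cannot contain $y_i$ without $x_i$. If it contains
neither then $c(D_jE_j)=c(E_j)$. The same is true if it contains both,
as $D_j$ is then a prefix of $E_j$ that includes the first $y_i$. If it
contains $x_i$ but not $y_i$ then $c(D_jE_j)>c(E_j)$. Hence $c(Z_i)=1$
exactly when the last case never arises.
\end{proof}

\begin{thm}\label{main}
Fifth-order matching is undecidable, even for pure problems with one
unknown. Fifth-order interpolation is also undecidable.
\end{thm}
\begin{proof}
The system $P$ is computable from the layout problem. For
$\kappa=\kappa_0$, a pointer $p_i$ occurs in $Z_i$ as often as it does
in $C_1\dots C_{n+1}$. So, by Proposition~\ref{evaluate}, $t_L$
satisfies (C$_\gamma$) for all $\gamma\in\Gamma_0$ exactly when $L$ is
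proper. By Propositions~\ref{evaluate} and \ref{spans}, it therefore
satisfies all the counting equations exactly when $L$ solves the layout
problem.

If $L$ is a solution then $t_L$ solves $P$, by Fact~\ref{easy}.
Conversely, if $P$ is solvable then it has a closed pure solution, by
Fact~\ref{pure} with $t_0=\lambda\overline r\,z.z$.
Proposition~\ref{extract} gives a layout $L$ such that $t_L$ satisfies
the counting equations, and so $L$ is a solution. The theorem follows
from Proposition~\ref{pcp} and Fact~\ref{interp}.
\end{proof}

\begin{cor}\hfill
\begin{enumerate}[\em(1)]
\item Matching of order at most $n$ is decidable if, and only if,
$n\le4$.
\item No computable function of a fifth-order interpolation problem
bounds the size, or the depth, of its smallest solution.
\item Fifth-order matching is undecidable with any number of base types.
\item Fifth-order matching modulo $\beta$ is undecidable.
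\end{enumerate}
\end{cor}
\begin{proof}
(1) Matching of order at most $4$ is decidable \cite{Pad2}.

(2) Take the interpolation problems of Theorem~\ref{main}. The proofs of
Facts~\ref{interp} and \ref{pure} turn a bound for some solution into a
computable bound on the depth of a pure solution. There are only
finitely many closed pure normal terms of type $A$ and a given depth,
and each can be tested.

(3) In the proof of Fact~\ref{pure}, replace only those $c$ whose type
ends in $\Nil$. In the normal form of the result every head is then a
bound variable whose type is built from $\Nil$. So further base types do
not make $P$ solvable.

(4) Put both sides of the problem in $\eta$-long normal form. Terms in
$\eta$-long form are closed under substitution and $\beta$-reduction, so
an $\eta$-long solution modulo $\beta\eta$ is a solution modulo $\beta$
(see \cite{Sto}). The converse is immediate.
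\end{proof}

\section{Two restrictions}
\label{restrict}

In the reduction, both the right side and the type of the unknown depend
on the instance. Either one can be fixed.

\begin{thm}
It is undecidable whether a pure problem $v=\lambda g\,w.\,g\,w$, where
$g:S$ and $v$ has one unknown of order $5$, is solvable.
\end{thm}
\begin{proof}
Each equation of $P$ has the form $v'=s\,d$, where $s$ has no
repetitions. For $x\in\{a,b,f,e,h\}$, form the term $\lambda g\,w.\,v''$,
where $v''$ is $v'$ with $g$ for $x$, with $\eps$ for the other four
letters and with $w$ for $d$. If $x$ is not in $s$, take the successor
$\lambda g\,w.\,g\,v''$ instead. For each two consecutive letters $x,y$
of $s$, form one more term $\lambda g\,w.\,v''$ in the same way but with
$\ex w$ for $y$.

When a closed pure term is substituted for $X$, the term $v'$ becomes a
word $s'\,d$ and these terms become Church numerals. They are all $1$
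exactly when $s'$ has each letter of $s$ once, has no other letter, and
has them in the order of $s$; that is, when $s'=s$. Let $v$ be the
composite, as functions $S\to S$, of these terms for all the equations.
Composition multiplies numerals. So $v=\lambda g\,w.\,g\,w$ and $P$ have
the same closed pure solutions, and Fact~\ref{pure} applies.
\end{proof}

\begin{thm}
There is a type $A$ of order $5$ such that matching is undecidable for
pure problems whose only unknown has type $A$.
\end{thm}
\begin{proof}
There is a fixed family of pairs $(\alpha_k,\alpha'_k)$, $k\in I_0$, for
which the following is undecidable. Given a nonempty string
$c_1\dots c_l$ over $\Sigma$, is there a sequence $i_1,\dots,i_m$ in
$I_0$ with
\[ c_1\dots c_l\,\alpha_{i_1}\dots\alpha_{i_m}
   =\alpha'_{i_1}\dots\alpha'_{i_m}\,? \]
This is the reduction to the modified correspondence problem
\cite[Section 8.5]{HU} applied to a universal machine; only its initial
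pair depends on the input. For each $c\in\Sigma$ add an index $\dot c$
with the pair $(c,\eps)$, and let $J$ be the set of new indices. Take
the layout problem of Proposition~\ref{pcp} for $I=I_0\cup J$. Add the
constraints $\In(a,J\cup\{\Mid\})$ for kinds in $J$, and
$\In(a,\Sigma\cup\{\#,\omega\})$ for kinds in $\Sigma\cup\{\#\}$. In a
solution, the kinds from $J$ now form an initial segment of the sequence
$k_m,\dots,k_2$ of (\ref{post}) and occur nowhere else. So the answer for
$c_1\dots c_l$ is positive exactly when there is a solution whose kinds
from $J$, by decreasing level, are $\dot c_1,\dots,\dot c_l$.

This layout problem is fixed, and hence so are $A$ and $P$. Take new
parameters $e_c:S$. Let
$\Theta_{\dot c}=\lambda m\,a\,b\,f.\;e\,(m\la a,\;b\mapsto e_c\,b,\;f\ra)$
and $\Theta_k=\Id$ for $k\notin J$. Add to $P$ the equation
\begin{equation}\label{input}
X[\Theta,hb]\;a\;b\;f=e^l\,h\,e_{c_1}\dots e_{c_l}\,b\;d.
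\end{equation}
If $L$ is a solution of the required form then $t_L$ satisfies
(\ref{input}).

Conversely, let the closed pure term $t$ satisfy $P$ and (\ref{input}),
and use the notation of Section~\ref{shape}. For active $j\ge1$ the
string $s(b_j)$ is a power of $b_{j^-}$, and (S2) forces it to be
$b_{j^-}$. Erasing $e$ and the $e_c$ turns $\Theta$ into $\Id$. So
$G(b_j)[\Theta,hb]$ is a string, namely $b_{j^-}$ with some of these
letters inserted. Each inserted letter appears after $h$ in the left
side of (\ref{input}), so none is $e$.

Now evaluate $G(b_j)$ in the same way but leave the $r_k$ with $k\in J$
free. An outermost such $r_k$ in the normal form would insert an $e$. So
there is none, and $G(b_j)[\Theta,hb]=b_{j^-}$. Hence the letters $e_c$
in the left side of (\ref{input}) list the kinds from $J$ at active
levels, by decreasing level. The layout of Proposition~\ref{extract} is
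therefore a solution of the required form.
\end{proof}

\begin{rem}
The two restrictions cannot be combined. By Statman's finite
completeness theorem \cite{Stat82,SD}, for each closed pure $u$ there is
a finite model in which a closed pure term has the value of $u$ only if
it equals $u$. If $A$ is also fixed then the values of the closed pure
terms of type $A$ form a fixed finite set. Whether a pure problem $v=u$
has a closed pure solution is decided by trying each of them. \qed
\end{rem}

\section{Unfolding does not preserve solutions}
\label{unfold}

Theorem~\ref{main} is incompatible with the bound in
\cite[Theorem 9.11]{St}. The proof of that bound unfolds tiles of a
solution, and appeals to \cite[Proposition 9.7]{St} for the claim that
the outcome of each play is unchanged. The following example shows that
this claim fails. We use the terminology of \cite{St}. Nothing in the
previous sections depends on the example.

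\begin{exa}
Let $g:S$ and $c:\Nil$ be constants. Consider the fifth-order equation
$X\,v_1\,v_2=g\,c$, where
\[ v_1=\lambda m\,k.\;m\,(\lambda u.\,k\,(m\,(\lambda s.s))),\qquad
   v_2=\lambda h.\;h\,(h\,c), \]
with $m:(S,\Nil)$ and $k,h:S$. The term $v_1$ is a small version of
$\Copy_{-,f}$. The equation is solved by
\[ t=\lambda r\,z.\;r\,(\lambda p.\,z\,(\lambda y.\,p\,y))\,
   (\lambda w.\,g\,w), \]
because $m$ is bound to $\lambda p.\,p\,(p\,c)$, so that
$m\,(\lambda s.s)=c$ and $m\,(\lambda u.\,g\,c)=g\,c$. The game has one
play $\pi$, with $21$ positions. Its p-partition
\cite[Definition 8.13]{St} is as follows.
\[ \begin{array}{lll}
\text{tile}&\text{interval}&\text{end of the interval}\\ \hline
\tau_1=r(\lambda p,\lambda w)\quad&\pi(2,3)&\lambda p\,@\,\tau_1\\
\tau_2=z(\lambda y)&\pi(4,5)&\lambda y\,@\,\tau_2\\
\tau_3=p(\lambda)&\pi(6,7)&\lambda w\,@\,\tau_1\\
\tau_4=g(\lambda)&\pi(8,9)&\lambda\,@\,\tau_4\\
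\tau_5=w&\pi(10,15)\quad&\lambda\,@\,\tau_3\\
\tau_6=y&\pi(16,21)&\text{final state}
\end{array} \]
The right term changes only in $\pi(8,9)$, so the x-special tiles are
$\tau_4$ and $\tau_6$. The top tile $\tau_1$ has the family
$\{\tau_1,\tau_3,\tau_5\}$, which contains neither. It is therefore
unfoldable at its first dependent $\tau_3$ \cite[Definition 9.5]{St}.
Unfolding \cite[Definition 9.6]{St} replaces $\tau_3$ by
$r(\lambda p.\,p(\lambda),\lambda w)$ and moves $\tau_4$ beneath the new
leaf $\lambda w$. With the dummy constant $d$ beneath the vacated leaf,
the extracted term is
\[ t'=\lambda r\,z.\;r\,\big(\lambda p.\,z\,(\lambda y.\;
   r\,(\lambda p'.\,p'y)\,(\lambda w'.\,g\,w'))\big)\,(\lambda w.\,d). \]
Now $v_1\,(\lambda p'.\,p'y)\,(\lambda w'.\,g\,w')=g\,y$. Hence
$t'\,v_1\,v_2=g\,(g\,c)$, and $t'$ is not a solution. \qed
\end{exa}

In $t$, the second call of $m$ binds $p$ to the identity for the rest of
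the play. The lowered tile in $t'$ makes a fresh call to $v_1$ each time
it is reached, and so loses that binding. A family of tiles can thus
control how often a constant is produced even though the right term is
unchanged in each of its own intervals. The operators $\Copy_{v,F}$ rely
on this effect.

\section{Conclusion}

Matching modulo $\beta\eta$ is decidable up to order $4$ and undecidable
from order $5$ onwards. The boundary in terms of the right side is also
narrow: the atoms case is decidable at every order \cite{Pad1}, whereas
the numeral $1$ gives undecidability. The difference is that this right
side can require a letter to be produced exactly once.

The terms $t_L$ have unboundedly many variables in scope, as they must.
If solutions are built from a given finite stock of variables and
constants then they form a regular set \cite{St07}, and our result is
consistent with that. Results whose proofs invoke decidability of
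unrestricted matching need to be re-examined.

The proof here has not been machine-checked. It uses little more than
normalisation, one logical relation and combinatorics of words, so a
mechanisation in the style of \cite{Dud} should be feasible. We have
made no attempt to minimise the type $A$, and it would be interesting to
know which fifth-order types have a decidable matching problem.

\end{document}
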